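\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fl}{\F_\ell}
\newcommand{\Fq}{\F_q}
\newcommand{\Zl}{\Z_\ell}
\newcommand{\Ql}{\Q_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\step}[1]{\bigskip\noindent\framebox{\textbf{#1}}\par\nopagebreak\medskip}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
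\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}

\title{Comparison and evaluation of Galois representations\\ with an exponent independent of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that one can decide whether two abelian varieties of fixed dimension over $\Fq$ are isogenous, and hence whether two curves have the same zeta function, in expected time $(\log q)^{3+o(1)}$. The exponent is $3$ in every dimension and every characteristic, and the answer comes with a certificate that can be checked in time $(\log q)^{2+o(1)}$. The method does not count points. We also show that the points themselves can be counted with exponent $4+\varepsilon$ in every dimension, after a subexponential precomputation that depends either only on the field or only on the variety. In particular, the zeta functions of a curve over $\Q$ at any $X^\varepsilon$ primes below $X$ can be found in time $O\big((\log X)^{4+\varepsilon}\big)$ per prime.
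\end{abstract}

Section \ref{Intro} recalls why the cost of the known algorithms grows with the dimension, and states our results. Section \ref{Walk} explains how to move through a Tate module without writing down any torsion point of large order. We use this to certify isogeny in section \ref{Certif}, and to count points over a fixed field in section \ref{Count}. The last section \ref{Resolvents}, which is independent of these, deals with a fixed Galois representation and a varying prime.

\section{Introduction}\label{Intro}

Let $A$ be an abelian variety of dimension $g$ over $\Fq$, and let $P_A(t) \in \Z[t]$ be the characteristic polynomial of its Frobenius endomorphism $\pi$. Schoof \cite{Schoof} and Pila \cite{Pila} proved that $P_A$ can be computed in time polynomial in $\log q$ when the shape of the equations of $A$ is fixed. This approach was carried over to the coefficients of modular forms in \cite{CE}, and recently to surfaces in \cite{SV}. For modular forms, Mascot \cite{Mascot} made it both practical and rigorous: he tabulates and certifies the mod $\ell$ representations once and for all, and then reads off the Frobenius at any large prime by means of the resolvents of \cite{Dok}.

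All of these methods describe a mod $\ell$ representation by explicit polynomials, for primes $\ell$ of size up to about $\log q$. For a representation of dimension $n$ with large image, these polynomials have degree $\ell^{\Theta(n)}$, so the exponent of $\log q$ in the running time grows with $n$. It is $5$ for Schoof's algorithm, and heuristically $4$ after the improvements of Elkies and Atkin; it is $8$ for abelian surfaces (cf. \cite[section 1]{Kieffer}), and $O(g)$ for hyperelliptic curves of genus $g$ \cite{AGS}. An exponent independent of $g$ is known in small characteristic, on a quantum computer \cite{Ked}, and, thanks to Harvey \cite{Har14,Har15}, on average over \emph{all} the primes up to a given bound.

By Tate's theorem \cite{Tate}, $A$ and $B$ are isogenous if and only if their $\ell$-adic representations are isomorphic, that is to say $P_A = P_B$. As far as we know, the only general way to decide this has been to compute both polynomials. Our main result is that this can be avoided. We write $m_A(\lambda)$ for the multiplicity of $\lambda \in \overline\Q$ as a root of $P_A$. The word \emph{family} is defined at the end of this section; the abelian varieties, or the Jacobians of the curves, that are given by equations of bounded degree in a fixed projective space form a family.

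\begin{thm}\label{thm_isog}
Fix two families of abelian varieties. There is a Las Vegas algorithm which, given a finite field $\Fq$ and members $A$, $B$ of these families over $\Fq$, computes for all $(a,b) \neq (0,0)$ the number of $\lambda$ such that $m_A(\lambda)=a$ and $m_B(\lambda)=b$, in expected time $(\log q)^{3+o(1)}$.

The output comes with a certificate of $O(\log^2 q)$ bits, which can be checked deterministically in time $(\log q)^{2+o(1)}$.
\end{thm}

\begin{cor}\label{cor_isog}
Within the same bounds, and over $\Fq$ as well as over $\overline{\F}_q$, one can compute the rank of $\Hom(A,B)$, and decide whether $A$ is isogenous to $B$, or to an abelian subvariety of $B$. One can also decide whether $A$ is supersingular, and whether two curves have the same zeta function.
\end{cor}

This is faster than Schoof's method and its improvements even for elliptic curves. The same technique also measures how close $P_A$ and $P_B$ are $\ell$-adically. We may therefore locate $P_A$ by comparing $A$ with a stock of reference varieties, and this leads to the following.

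\begin{thm}\label{thm_field}
Fix a family of abelian varieties and $\varepsilon>0$. Given a finite field $\Fq$ of odd characteristic, one can build in expected time $O(q^\varepsilon)$ a table with whose help $P_A$ can be computed, for every member $A$ of the family over $\Fq$, in expected time $(\log q)^{4+o(1)}$.
\end{thm}

In the setting of \cite{CE} and \cite{Mascot}, it is the representation that is fixed and the prime that varies. Let $R$ be the ring of integers of a number field, and let $n$, $N_0$ and $c$ be positive integers. By a \emph{compatible system}, we mean a collection of elements $a_p \in R$ indexed by the primes $p \nmid N_0$, with all complex conjugates of $a_p$ bounded by $p^c$, such that for infinitely many primes $\ell$ there is a continuous representation
\[ \rho_\ell \colon \Gal(\overline\Q/\Q) \longrightarrow \GL_n(R \otimes \Zl) \]
which is unramified at each $p \nmid \ell N_0$ and has trace $a_p$ at $\Frob_p$. By the work of Deligne, newforms and the cohomology groups of smooth projective varieties over $\Q$ yield compatible systems.

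\begin{thm}\label{thm_rep}
Fix $\varepsilon>0$.
\begin{enumerate}[label=(\roman*)]
\item Fix a compatible system. For every $X$, there exists a table of $O(X^\varepsilon)$ bits with whose help a fixed Las Vegas algorithm computes $a_p$, for every prime $p \leqslant X$ not dividing $N_0$, in expected time $O\big((\log X)^{4+\varepsilon}\big)$.
\item Fix an abelian variety $A$ over $\Q$. Given any $M$ primes $p \leqslant X$ of good reduction, and no table, the polynomials $P_{A \bmod p}$ can be computed in expected total time
\[ O\big( X^\varepsilon + M (\log X)^{4+\varepsilon} \big). \]
\end{enumerate}
\end{thm}

Harvey's algorithms spend $(\log X)^{4+o(1)}$ per prime when they treat all the primes up to $X$. Part (ii) reaches essentially the same cost on any set of $X^\varepsilon$ primes, such as the first $X^\varepsilon$ primes after $X/2$.

All of these results are unconditional. We have not managed to remove the tables: whether a \emph{single} polynomial $P_A$ can be computed from scratch with an exponent independent of $g$ remains open, cf. remark \ref{rk_limit}. Besides, our implied constants depend on the dimension and are certainly very large, and we have neither estimated them nor implemented the algorithms.

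\bigskip

The idea behind the three theorems is to keep $\ell$ fixed, and to climb the $\ell$-adic tower up to a level $\ell^k$ of the size of a power of $q$. The whole of this level is out of reach, but we only follow one branch that is stable under Frobenius, and each step along it amounts to solving equations of bounded degree.

The closest earlier work is Sutherland's test for the supersingularity of an elliptic curve \cite{Suth}, which follows paths of length $O(\log q)$ in Kohel's isogeny volcanoes \cite{Kohel}, and also runs in cubic time; for supersingularity tests in dimension $2$, see \cite{CLR}. The chains of lattices that we use are those of Tate's proof of his theorem \cite{Tate}, and we control their polarisations by a form of Zarhin's trick \cite{Zarhin}. Long chains of isogenies out of a product are familiar from the attacks on SIDH (cf. \cite{Robert}), where, unlike here, the torsion points that generate the kernel are given. Finally, theorem \ref{thm_rep} relies on the data structure for polynomial evaluation of Kedlaya and Umans \cite{KU}.

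\paragraph*{A word on notation}\mbox{}

A \emph{family} is a polarised abelian scheme $\mathcal{A}$ over a scheme $S$ of finite type over $\Z$. Its \emph{members} over $\Fq$ are the fibres $\mathcal{A}_s$ for $s \in S(\Fq)$, and they are input as the coordinates of $s$ in one of finitely many affine charts. Treating the connected components of $S$ separately, we assume that the dimension and the degree of the polarisation are constant. A product of families is a family.

This covers the usual ways of presenting the input. Indeed, consider the systems of homogeneous equations of bounded degree in a fixed number of variables. Their space of coefficients splits into finitely many locally closed strata over which the zero scheme is flat. Over the open parts where the fibres are smooth and geometrically connected curves, we take the relative Jacobian. For abelian varieties, we add the coordinates of the origin to the data, and apply \cite[theorem 6.14]{GIT}.

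Time is counted in bit operations, with random access to the tables. A Las Vegas algorithm uses random bits, but its output is always correct. The algorithms and the implied constants may depend on everything that has been declared fixed. We will use freely that arithmetic in $\Fq$ costs $(\log q)^{1+o(1)}$, and that polynomials of bounded degree over $\Fq$ can be factored in expected time $(\log q)^{2+o(1)}$, cf. \cite[chapter 14]{GG}.

\section{Walking through the lattices}\label{Walk}

Fix a family of dimension $g$, and let $n=2g$. Call a prime $\ell$ \emph{admissible} if $\ell \equiv 1 \bmod 4$ and if $\ell$ does not divide the degree of the polarisation. In this section, we fix an admissible $\ell$, and we let $A$ be a member of the family over a field $\Fq$ of characteristic $p \neq \ell$. We set $T = T_\ell A$ and $V = T \otimes \Ql$. A \emph{marked lattice} is a pair $(L,e)$, where $L \subset V$ is a $\pi$-stable $\Zl$-lattice and $e=(e_1,\dots,e_n)$ is a basis of $L/\ell L$.

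\begin{pro}\label{pro_step}
Marked lattices can be represented by $O(\log q)$ bits, in such a way that each of the following operations takes expected time $(\log q)^{2+o(1)}$.
\begin{enumerate}[label=(O\arabic*)]
\item\label{O1} Given $A$, produce $(T,e)$ for some $e$. If the family is a product, then $e$ may be taken to be a union of bases of the $\ell$-torsion of the factors.
\item\label{O2} Given $(L,e)$, find the matrix of $\pi$ on $L/\ell L$ in the basis $e$.
\item\label{O3} Given $(L,e)$ and $\gamma \in \GL_n(\Fl)$, produce $(L,e\gamma)$.
\item\label{O4} Given $(L,e)$ and $w$ such that $W=\langle e_1,\dots,e_w \rangle$ is $\pi$-stable, produce $(L',e')$, where $L'$ is the preimage of $W$ in $L$, and $e'$ is some basis whose image by $L'/\ell L' \rightarrow L/\ell L$ is $(e_1,\dots,e_w,0,\dots,0)$.
\end{enumerate}
\end{pro}

What matters is that the cost does not depend on the index of $L$ in $T$. The proof occupies the next two subsections.

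\subsection{From lattices to points of a moduli space}

Each stable lattice is the Tate module of a variety isogenous to $A$, but this variety need not have a polarisation of small degree. We get round this by working with $A \times A$.

Fix $i \in \Zl$ such that $i^2=-1$, and let $N \in \{3,4\}$ be prime to $p$. Let $Y$ be an abelian scheme of dimension $n$ over a $\Z[1/\ell N]$-scheme, let $\varphi$ be a polarisation of $Y$ of the same degree as the product polarisation of $A \times A$, and let $\iota$ be an automorphism of $(Y,\varphi)$ such that $\iota^2=-1$. Then $T_\ell Y = T^+ \oplus T^-$, where $\iota$ acts on $T^\pm$ as $\pm i$. The Weil pairing is perfect and invariant under $\iota$, so $T^+$ and $T^-$ are isotropic, dual to each other, and of rank $n$. We define a \emph{frame} to be a tuple $(Y,\varphi,\iota,\nu,e)$, where $\nu$ is a basis of $Y[N]$ and $e$ is a basis of $T^+/\ell T^+ \subset Y[\ell]$.

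Since $N \geqslant 3$, the triples $(Y,\varphi,\nu)$ have no non-trivial automorphisms, and they admit a fine moduli scheme of finite type over $\Z[1/\ell N]$ (cf. \cite[theorem 7.9]{GIT} and the remark that follows it). The automorphism scheme of a polarised abelian scheme is finite, and the scheme of bases $e$ is finite \'etale. Frames are therefore classified by a scheme $\cM$ of finite type over $\Z[1/\ell N]$. The group
\[ \Gamma = \GL_{2n}(\Z/N\Z) \times \GL_n(\Fl) \]
acts on $\cM$ by changing $\nu$ and $e$, and its second factor acts freely because $(Y,\varphi,\nu)$ is rigid.

Given a frame and $0 \leqslant w \leqslant n$, let $L' \subseteq T^+$ be the preimage of $\langle e_1,\dots,e_w\rangle$, let $L'^\perp \supseteq T^-$ be the dual lattice, and set $T' = L' \oplus L'^\perp$. Then $\ell^{-1}T'/T_\ell Y$ is a finite \'etale subgroup of $Y[\ell^2]$. Let $Y'$ be the quotient of $Y$ by this subgroup, and let $\psi$ be the quotient map divided by $\ell$. This quasi-isogeny is an isomorphism away from $\ell$, and it identifies $T'$ with $T_\ell Y'$. As $T'$ is self-dual and stable under $\iota$, it carries $(\varphi,\iota,\nu)$ to data $(\varphi',\iota',\nu')$ of the same kind on $Y'$, with $\deg \varphi' = \deg \varphi$. The bases $e'$ of $L'/\ell L'$ that map to $(e_1,\dots,e_w,0,\dots,0)$ form a finite \'etale cover $\cH_w$ of $\cM$, and we obtain a correspondence
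\begin{equation}\label{eq_hecke}
\cM \longleftarrow \cH_w \longrightarrow \cM
\end{equation}
whose second arrow classifies the frame $(Y',\varphi',\iota',\nu',e')$.

Now take $Y=A\times A$ with the product polarisation and with $\iota(x,y)=(-y,x)$, and fix a basis $\nu$ of $Y[N](\overline\F_q)$. The map $x \mapsto (x,-ix)$ identifies $T$ with $T^+$ and commutes with $\pi$. If $L \subset V$ is $\pi$-stable, then so is $L \oplus L^\perp$, because $\pi L = L$ and $\pi$ multiplies the Weil pairing by the unit $q$. Thus $L \oplus L^\perp$ is the Tate module of an abelian variety $Y_L$ \emph{defined over $\Fq$}, to which $\varphi$, $\iota$ and $\nu$ carry over as above. We represent the marked lattice $(L,e)$ by the point
\[ [L,e] = (Y_L,\varphi,\iota,\nu,e) \in \cM(\overline\F_q). \]
(Distinct marked lattices may have the same representative, which is harmless.) Let $\sigma$ be the $q$-th power automorphism of $\overline\F_q$. Since $(Y_L,\varphi,\iota)$ is defined over $\Fq$, we have
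\begin{equation}\label{eq_frob}
\sigma\big([L,e]\big) = [L,e] \cdot (\gamma_N,\gamma),
\end{equation}
where $\gamma$ is the matrix of $\pi$ in the basis $e$, and $\gamma_N$ is its matrix in the basis $\nu$, which does not depend on $L$. In particular, all the points $[L,e]$ are defined over the extension $\F$ of $\Fq$ whose degree is the exponent of $\Gamma$. For the same reason, so are the points of $\cH_w$ above $[L,e]$ when $\langle e_1,\dots,e_w\rangle$ is $\pi$-stable.

\subsection{The cost of a step}

The schemes $\cM$ and $\cH_w$, the action of $\Gamma$ and the maps \eqref{eq_hecke} do not depend on $q$, except through the choice of $N \in \{3,4\}$. In affine charts, they are described by finitely many polynomials over $\Z$, which play the part of modular polynomials and which we build into the algorithm. Applying one of these maps to a point over $\F$, or comparing two points, thus takes $O(1)$ operations in $\F$. To find the $\F$-points in a fibre of a fixed finite morphism, we note that each of their coordinates satisfies a known monic equation of bounded degree; we solve these equations and try all the combinations.

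As $[\F:\Fq]$ is bounded, we can construct $\F$ and the matrix of $\sigma$ on it in expected time $(\log q)^{2+o(1)}$. We then proceed as follows.

For \ref{O1}, let $S'$ be the finite \'etale cover of $S[1/\ell N]$ that classifies the bases of $\mathcal{A}[N]$ and of $\mathcal{A}[\ell]$; for a product family, we take the product of these covers. The construction of $Y=A \times A$ defines a morphism $S' \rightarrow \cM$. We find a point $s' \in S'(\F)$ above $s$, and map it to $\cM$. The group of changes of bases acts simply transitively on the fibre of $S'$, so by comparing $\sigma(s')$ with the translates of $s'$ we also learn $\gamma_N$.

For \ref{O2}, we try all the $\gamma \in \GL_n(\Fl)$ in \eqref{eq_frob}; exactly one fits, since this group acts freely. For \ref{O3}, we apply $(1,\gamma) \in \Gamma$. For \ref{O4}, we find a point of $\cH_w(\F)$ above $[L,e]$, and apply the second arrow of \eqref{eq_hecke}. This proves proposition \ref{pro_step}. \qed

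\begin{rk}\label{rk_certif}
Randomness is only used to construct $\F$ and to find points in fibres, and \emph{any} point of the fibre will do. If the polynomial defining $\F$ and these points are supplied, then after one irreducibility test and one computation of $\sigma$, each operation can be checked deterministically with $O(1)$ operations in $\Fq$.
\end{rk}

\subsection{Generating a submodule one digit at a time}

We cannot write down a vector of $T$ to high precision. The next lemma shows that we can nevertheless measure the submodule that it generates, provided that we do not care about its digits beyond the first.

\begin{lem}\label{lem_walk}
Let $r$ be fixed. Given $\overline x_1,\dots,\overline x_r \in T/\ell T$ and $J \geqslant 1$, we can compute, with $O(J)$ operations of proposition \ref{pro_step}, integers $c_0,\dots,c_J$ with the following property. There exist lifts $x_j \in T$ of the $\overline x_j$ such that the module
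\[ M = T/\Lambda, \qquad \Lambda = \Zl[\pi] x_1 + \dots + \Zl[\pi] x_r, \]
satisfies $\dim_{\Fl} \ell^k M/\ell^{k+1} M = c_k$ for all $k \leqslant J$.
\end{lem}

\begin{proof}
Start with $L_0=T$ and $x_j^{(0)} = \overline x_j$. Suppose that we have a marked lattice $L_k$, and the coordinates of classes $x_j^{(k)} \in L_k/\ell L_k$. Thanks to \ref{O2}, we can find the smallest $\pi$-stable subspace $W_k$ that contains these classes. We set $c_k = n - \dim W_k$, and we use \ref{O3} and \ref{O4} to pass to the preimage $L_{k+1}$ of $W_k$. We know the map $L_{k+1}/\ell L_{k+1} \rightarrow L_k/\ell L_k$, and its image is $W_k$, so we may choose a preimage $x_j^{(k+1)}$ of each $x_j^{(k)}$.

Viewed as subsets of $T$, the cosets $x_j^{(0)} \supseteq x_j^{(1)} \supseteq \cdots$ are nested. Pick $x_j \in x_j^{(J)}$. Then $W_k$ is the image of $\Lambda$ in $L_k/\ell L_k$ for all $k \leqslant J$, so $L_{k+1} = \Lambda + \ell L_k$. By induction, $L_k = \Lambda + \ell^k T$ for $k \leqslant J+1$, whence $L_k/L_{k+1} \simeq \ell^k M/\ell^{k+1} M$.
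\end{proof}

\section{Certification of isogeny}\label{Certif}

\subsection{Reading off the multiplicities}

We keep the notation of section \ref{Walk}, and we now assume that $\ell>n$. For $r \geqslant 0$, let
\[ \kappa_r = \sum_\lambda \max\big( m_A(\lambda)-r, 0 \big). \]
We are going to see that $\kappa_r$ is the corank of the submodule generated by $r$ sufficiently general vectors. Since lemma \ref{lem_walk} gives us no control over the lifts, it is essential that this be a condition modulo $\ell$ only, even when the eigenvalues of $\pi$ are $\ell$-adically very close to each other.

\begin{lem}\label{lem_good}
Let $r \geqslant 1$, and let $J$ be such that $\ell^J \geqslant (4q)^{n^2}$. For $x_1,\dots,x_r \in T$, define $\Lambda$ and $M$ as in lemma \ref{lem_walk}. Then
\[ \dim_{\Fl} \ell^J M/\ell^{J+1} M \geqslant \kappa_r. \]
Moreover, there exist $\overline x_1,\dots,\overline x_r \in T/\ell T$ such that equality holds for \emph{all} their lifts.
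\end{lem}

\begin{proof}
The action of $\pi$ on $V$ is semisimple (cf. \cite{Tate}), so its minimal polynomial $Q(t)$ is the squarefree part of $P_A$, and lies in $\Z[t]$. Let $E$ be a splitting field of $Q$ over $\Ql$, with ring of integers $\cO$ and residue field $\mathbf{k}$. For each root $\lambda$ of $Q$, the projector of $V \otimes E$ onto the $\lambda$-eigenspace is
\[ \operatorname{pr}_\lambda = \frac{Q_\lambda(\pi)}{Q'(\lambda)}, \qquad \text{where } Q_\lambda(t) = \frac{Q(t)}{t-\lambda} \in \cO[t]. \]
The $\cO$-module $T_\lambda = \operatorname{pr}_\lambda(T \otimes \cO)$ is free of rank $m_A(\lambda)$. Let $\Lambda_\lambda \subseteq T_\lambda$ be the $\cO$-span of the $\operatorname{pr}_\lambda x_j$, and let $r_\lambda = \min\big(r,m_A(\lambda)\big)$. As $\Lambda \otimes E = \bigoplus_\lambda \Lambda_\lambda \otimes E$ and $\rk \Lambda_\lambda \leqslant r_\lambda$, we have
\begin{equation}\label{eq_rank}
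\dim_{\Fl} \ell^J M/\ell^{J+1}M \geqslant \rk M = \sum_\lambda \big( m_A(\lambda) - \rk \Lambda_\lambda \big) \geqslant \kappa_r.
\end{equation}

Call $(x_1,\dots,x_r)$ \emph{good} if, for every $\lambda$, the images of the $x_j$ in $T_\lambda \otimes \mathbf{k}$ span a subspace of dimension $r_\lambda$. This only depends on the $x_j$ modulo $\ell T$. The map $(T/\ell T) \otimes \mathbf{k} \rightarrow T_\lambda \otimes \mathbf{k}$ is surjective, so some minor of size $r_\lambda$ of the matrix of these images is a nonzero polynomial over $\mathbf{k}$ in the coordinates of the $\overline x_j$. The product over $\lambda$ of these minors has degree $\sum r_\lambda \leqslant n < \ell$, so it does not vanish on the whole of $\Fl^{nr}$. Good tuples therefore exist.

Suppose that $(x_1,\dots,x_r)$ is good. By Nakayama's lemma, each $\Lambda_\lambda$ is then a direct summand of $T_\lambda$ of rank $r_\lambda$, so the second inequality in \eqref{eq_rank} is an equality. To deal with the first one, we must show that $\ell^J$ kills the torsion of $M$.

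Let $y \in T$ have a nonzero multiple in $\Lambda$. Then $\operatorname{pr}_\lambda y$ lies in $T_\lambda \cap (\Lambda_\lambda \otimes E) = \Lambda_\lambda$. Let $\delta = \prod_\lambda Q'(\lambda)$. Since $\delta \operatorname{pr}_\lambda \in \cO[\pi]$, we have $\delta \Lambda_\lambda \subseteq \Lambda \otimes \cO$, and so
\[ \delta y = \sum_\lambda \delta \operatorname{pr}_\lambda y \in (\Lambda \otimes \cO) \cap T = \Lambda. \]
But $\delta$ is the discriminant of $Q$ up to sign, and the complex roots of $Q$ have modulus $\sqrt q$. It is thus a nonzero integer with $|\delta| \leqslant (2\sqrt q)^{n(n-1)} \leqslant \ell^J$, so that $\ell^J y \in \Lambda$.
\end{proof}

\begin{pro}\label{pro_mult}
For $A$ in a fixed family, the number of roots of $P_A$ of each multiplicity can be computed and certified within the bounds of theorem \ref{thm_isog}.
\end{pro}

\begin{proof}
Fix two admissible primes larger than $n$, and let $\ell$ be one of them which is distinct from $p$. Let $J=O(\log q)$ be minimal in lemma \ref{lem_good}. For each $1 \leqslant r \leqslant n$, run lemma \ref{lem_walk} on all of the $\ell^{nr}=O(1)$ tuples of $(T/\ell T)^r$. By lemma \ref{lem_good}, the smallest of the values $c_J$ thus obtained is $\kappa_r$. We also know that $\kappa_0=n$ and $\kappa_{n+1}=0$, and the number of roots of multiplicity exactly $r$ is $\kappa_{r-1}-2\kappa_r+\kappa_{r+1}$.

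We have used $O(\log q)$ operations of proposition \ref{pro_step}, whence the running time. The certificate is the one described in remark \ref{rk_certif}.
\end{proof}

\subsection{Comparing two varieties}

\begin{proof}[Proof of theorem \ref{thm_isog}]
Let $u = 2\dim A+1$, and apply proposition \ref{pro_mult} to $A \times B^u$. The multiplicity of $\lambda$ for this variety is $m_A(\lambda) + u\, m_B(\lambda)$. Since $0 \leqslant m_A(\lambda) < u$, it determines both $m_A(\lambda)$ and $m_B(\lambda)$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor_isog}]
By \cite[theorem 1]{Tate}, the rank of $\Hom_{\Fq}(A,B)$ is $\sum_\lambda m_A(\lambda) m_B(\lambda)$, and $A$ is isogenous over $\Fq$ to $B$ (resp. to an abelian subvariety of $B$) if and only if $m_A=m_B$ (resp. $m_A \leqslant m_B$). Two curves have the same zeta function if and only if their Jacobians are isogenous.

The quotient of two roots of $P_AP_B$ has bounded degree over $\Q$, so if it is a root of unity, then its order divides a fixed integer $d$. No further coincidences between eigenvalues appear above $\F_{q^d}$, so the answers over $\overline\F_q$ are the same as over $\F_{q^d}$. Finally, $A$ is supersingular if and only if all the $\lambda/\sqrt q$ are roots of unity. As the roots of $P_A$ are permuted by $\lambda \mapsto q/\lambda$, this amounts to saying that $\pi^d$ has a single eigenvalue.
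\end{proof}

\begin{rk}
Let $f$ and $f'$ be fixed newforms of weight $2$ and trivial nebentypus, with abelian varieties $A_f$ and $A_{f'}$. By the Eichler--Shimura relation, there is a nonzero homomorphism between the reductions of $A_f$ and $A_{f'}$ at a good prime $p$ if and only if $a_p(f)$ and $a_p(f')$ are conjugate over $\Q$. We can thus decide this in time $(\log p)^{3+o(1)}$, without computing either coefficient.
\end{rk}

\begin{rk}\label{rk_limit}
The operators $\pi$ and $(1+\ell)\pi$ have the same stable lattices $L$, and they act in the same way on each $L/\ell L$. The matrices returned by \ref{O2} therefore cannot reveal $P_A$ by themselves. In order to learn the eigenvalues, we have to compare them with eigenvalues that are already known, and this is what we do next.
\end{rk}

\section{Application to point counting}\label{Count}

We now prove theorem \ref{thm_field}. Let $g$ be the dimension of the family, let $n=2g$, let $q$ be odd, and let $\ell > n$ be a fixed admissible prime that does not divide $q$. We first explain how to find $P_A$ modulo a given power $\ell^{k_0}$.

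Let $E$ be the compositum of all the extensions of $\Ql$ of degree at most $n$, so that $P_A$ splits over $E$. These extensions are tame since $\ell>n$, and the tame Galois group of $\Ql$ is topologically generated by two elements. Hence $h=[E:\Ql]$ is bounded in terms of $n$, \emph{independently of $\ell$}. Let $\cO$ be the ring of integers of $E$, let $\varpi$ be a uniformiser, let $\ord$ be the valuation such that $\ord \varpi=1$, and let $e_E$ and $f_E$ be the ramification index and the residual degree. We set
\[ k = e_E k_0, \qquad b = nk, \qquad a = 2 f_E b = 2hnk_0. \]
For $\mu \in \cO^*$, let
\[ P_\mu(t) = N_{E/\Ql}\big( (t-\mu)(t-q/\mu) \big) \in \Zl[t]. \]

Choose a monic polynomial $f \in \Fq[x]$ of degree $2h$ with distinct roots in $\Fq$. Let $U$ be the affine line minus these roots, and for $z \in U$, let $B_z$ be the Jacobian of the curve $y^2=(z-x)f(x)$ of genus $h$. As $q$, $f$ and $z$ vary, these are members of one principally polarised family. We say that $B=B_z$, with $z \in U(\Fq)$, is a \emph{reference for $\mu$} if $B[\ell]$ is a cyclic $\Fl[\pi]$-module and $P_B \equiv P_\mu \bmod \ell^a$. Our table will contain a reference for one representative $\mu$ of each class in $(\cO/\varpi^b)^*$.

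\step{Step 1: Measuring $P_A$ at a point}

\begin{lem}\label{lem_measure}
Given $A$ and a reference $B$ for $\mu$, we can compute $\min\big(b, \ord P_A(\mu)\big)$ with $O(a)$ operations of proposition \ref{pro_step}.
\end{lem}

\begin{proof}
We apply lemma \ref{lem_walk} to $A \times B^n$, whose Tate module is $T_A \oplus T_B^n$, with $r=n$ and $J=a$. We take $\overline x_j = e_j + v_j$, where $e$ is a basis of $A[\ell]$, and $v_j$ generates the $j$-th copy of $B[\ell]$ over $\Fl[\pi]$; such a $v_j$ can be found thanks to \ref{O2}. Whatever they may be, the lifts $x_j$ define a $\Zl[t]$-linear map
\[ (\alpha,\beta) \colon \Zl[t]^n \longrightarrow T_A \oplus T_B^n \]
with cokernel $M$, where $t$ acts as $\pi$. Both $\alpha$ and $\beta$ are surjective by Nakayama's lemma. Besides, $\beta$ factors through $(\Zl[t]/P_B)^n$, which is free over $\Zl$ of the same rank as $T_B^n$, so $\ker \beta = P_B \, \Zl[t]^n$. It follows that
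\[ M \simeq T_A/\alpha(\ker \beta) = T_A/P_B(\pi) T_A. \]
Let $M_\mu = T_A/P_\mu(\pi)T_A$. Then $M/\ell^a M \simeq M_\mu/\ell^a M_\mu$, and this module has length $c_0+\dots+c_{a-1}$. If this sum is less than $a$, then one of its terms vanishes, so $\ell^a M_\mu=0$. In any case, we therefore obtain $\min(a, \operatorname{length} M_\mu)$.

Now the length of $M_\mu$, which may be infinite, is the $\ell$-adic valuation of
\[ \det P_\mu(\pi) = N_{E/\Ql}\big( P_A(\mu) P_A(q/\mu) \big). \]
By the functional equation $P_A(q/\mu) = q^g \mu^{-n} P_A(\mu)$, it equals $2f_E \ord P_A(\mu)$. As $a=2f_Eb$, the result follows.
\end{proof}

\step{Step 2: Locating the eigenvalues}

The quantity $\min\big(b,\ord P_A(\mu)\big)$ only depends on $\mu \bmod \varpi^b$, so the table allows us to compute it for every $\mu \in \cO^*$. Let $\lambda_1,\dots,\lambda_n \in \cO^*$ be the roots of $P_A$, repeated according to their multiplicity. For a disc $D = \mu+\varpi^j \cO$ with $\mu \in \cO^*$ and $0 \leqslant j \leqslant k$, let
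\[ \Phi(D) = \sum_{m=1}^n \min\big( j, \ord(\mu-\lambda_m) \big) \leqslant b. \]
We have $\Phi(\cO)=0$. If $j \geqslant 1$ and $D' = \mu+\varpi^{j-1}\cO$, then $\Phi(D)-\Phi(D')$ is the number of $\lambda_m$ that lie in $D$.

For $j \geqslant 1$, every $\mu' \in D$ satisfies $\ord P_A(\mu') \geqslant \Phi(D)$, with equality if no $\lambda_m$ is congruent to $\mu'$ modulo $\varpi^{j+1}$. The $n+1$ units $\mu+c\varpi^j$, for $c=0,\dots,n$, are distinct modulo $\varpi^{j+1}$ since $\ell>n$, so equality holds for one of them. Thus
\[ \Phi(D) = \min_{0 \leqslant c \leqslant n} \min\big( b, \ord P_A(\mu+c\varpi^j) \big), \]
and we can compute $\Phi(D)$ by $n+1$ calls to lemma \ref{lem_measure}.

We now determine, for $j=1,\dots,k$ in turn, the discs that contain a root. There are at most $n$ of them for each $j$, and each splits into $\ell^{f_E}=O(1)$ discs of the next size. After $O(k)$ calls to lemma \ref{lem_measure}, we know the $\lambda_m$ modulo $\varpi^k$, and hence $P_A$ modulo $\ell^{k_0}$. This takes $O(k_0^2)$ operations of proposition \ref{pro_step}.

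\step{Step 3: References are not too rare}

Let $G = \Sp_{2h}(\Z/\ell^a\Z)$.

\begin{lem}\label{lem_ref}
If $4h\,\# G \leqslant \sqrt q$, then for every $\mu \in \cO^*$, there are at least $q/(2\,\# G)$ values of $z \in U(\Fq)$ such that $B_z$ is a reference for $\mu$.
\end{lem}

\begin{proof}
Let $\chi(u) \in \Zl[u]$ be the characteristic polynomial of $\mu+q/\mu$ acting on $E$, and consider the algebras
\[ R_0 = \Zl[u]/\chi(u), \qquad R_1 = R_0[t]/(t^2-ut+q). \]
Multiplication by $t$ on $R_1$ has characteristic polynomial $P_\mu$. As $P_\mu(0)$ is a unit, $t^{-1}$ is a polynomial in $t$, and so is $u=t+q/t$. Hence $R_1$ is a cyclic $\Zl[t]$-module. Let $\tau \colon R_0 \rightarrow \Zl$ be the coefficient of $u^{h-1}$. The form $(x,y) \mapsto \tau(xy)$ on $R_0$ is perfect, so $(x,y) \mapsto \tau\big(\det_{R_0}(x,y)\big)$ is a perfect alternating form on $R_1 = R_0 \oplus R_0 t$, and $t$ multiplies it by $q$. Letting Frobenius act as $t$, we thus turn $R_1/\ell^a R_1$ into a finite \'etale group scheme $H$ over $\Fq$, with a perfect alternating pairing to the $\ell^a$-th roots of unity.

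Let $U' \rightarrow U$ be the scheme of the isomorphisms from $H$ to $B_z[\ell^a]$ that respect the pairings. It is finite \'etale of degree $\# G$, and $B_z$ is a reference for $\mu$ whenever $z$ lifts to $U'(\Fq)$.

By a theorem of J.-K.~Yu, the geometric monodromy group of $B_z[\ell]$ over $U$ is $\Sp_{2h}(\Fl)$, and this local system is tamely ramified (cf. \cite[theorem 4.1 and lemma 4.2]{Hall}). Since $\ell \geqslant 5$, no proper closed subgroup of $\Sp_{2h}(\Zl)$ surjects onto $\Sp_{2h}(\Fl)$ (cf. \cite[lemme 1]{SerreV}), so $U'$ is geometrically connected. The kernel of reduction modulo $\ell$ is a pro-$\ell$ group, so $U' \rightarrow U$ is tame as well. If the smooth completion of $U'$ has genus $g'$ and $c'$ geometric points at infinity, then $2g'-2+c' = (2h-1)\# G$ by the Riemann--Hurwitz formula, and Weil's bound gives
\[ \# U'(\Fq) \geqslant q - (2g'+c')\sqrt q \geqslant q - 2h\,\# G \sqrt q \geqslant q/2. \]
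At most $\# G$ of these points lie above the same $z$.
\end{proof}

\step{Step 4: Choosing the parameters}

Let $s$ be a large integer, fix $s+1$ admissible primes larger than $n$, and keep $s$ of them that do not divide $q$. For each of these $\ell$, let $k_0$ be the least integer such that $\ell^{sk_0} > 2^{n+1}q^g$. The coefficients of $P_A$ are at most $2^nq^g$ in absolute value, so they are determined by their residues modulo the $\ell^{k_0}$. Since $k_0=O(\log q)$, step 2 finds these residues in expected time $(\log q)^{4+o(1)}$.

It remains to build the table. We have $\ell^a = O(q^{2hng/s})$. There are fewer than $\ell^a$ references to find for each $\ell$, and $\# G \leqslant \ell^{4h^2a}$, so that
\[ \ell^a \,\# G = O(q^{C/s}) \]
for a constant $C$ that depends only on $g$. We take $s$ such that $C/s < \min(\varepsilon,1/2)$. The hypothesis of lemma \ref{lem_ref} then holds except for finitely many $q$, for which we simply count the points directly. For each $\mu$, we draw $z$ at random until $B_z$ is a reference. Each trial takes time polynomial in $\log q$, since $P_{B_z}$ can be computed by \cite{Pila,AH}, and cyclicity can be checked by \ref{O2}. The expected number of trials is $O(q^{C/s})$ in all, and theorem \ref{thm_field} is proved. \qed

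\begin{rk}
A query only looks at $O(\log q)$ entries of the table. If references could be constructed on demand with an absolute exponent, then points could be counted with an absolute exponent and with no table. We do not know how to do this; it resembles the problem of constructing an elliptic curve with a given number of points over a given field.
\end{rk}

\section{Replacing the resolvents}\label{Resolvents}

We finally prove theorem \ref{thm_rep}. The field cut out by a representation modulo $\ell^k$ has degree exponential in $k$, so we cannot afford even to read the resolvents of \cite{Dok} for it. Instead, we follow the decomposition fields of $p$ up the tower. Each step has bounded degree, but its equation has huge coefficients, so we first need a way to evaluate these quickly.

\subsection{Evaluating a huge polynomial modulo any prime}

The following lemma is the construction of \cite[section 5]{KU}, with a small change that makes the table independent of $p$.

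\begin{lem}\label{lem_KU}
Fix $0<\eta \leqslant 1$. Let $2 \leqslant D \leqslant X$, and let $F \in \Z[x]$ have degree less than $D$ and coefficients less than $2^D$ in absolute value. In time $(D \log X)^{O(1/\eta)}$, one can build a table that yields $F(u) \bmod p$, for any prime $p \leqslant X$ and any $u \in \F_p$, in time $(\log X)^{3+\eta+o(1)}$.
\end{lem}

\begin{proof}
We may assume that $X$ is large. Let $d = \lceil (\log X)^\eta \rceil$, and let $m = O(\log X)$ be the least integer such that $d^m \geqslant D$. Write the coefficients of $F$ in base $2$, and then the exponents of $x$ and of $2$ in base $d$. This gives
\[ F(x) = \widetilde F\big(x,x^d,\dots,x^{d^{m-1}},\, 2,2^d,\dots,2^{d^{m-1}}\big), \]
where $\widetilde F$ has coefficients in $\{0,\pm1\}$ and degree less than $d$ in each of its $2m$ variables. At integer points of $[0,X]^{2m}$, its values are at most $d^{2m}X^{2dm}$ in absolute value. By Chebyshev's estimate, they are determined by their residues modulo the primes $v \leqslant v_0$, for some $v_0=O(dm \log X)$. For each such $v$, we tabulate $\widetilde F$ on the whole of $\F_v^{2m}$. Since $v_0 \leqslant d^{O(1/\eta)}$ and $d^m \leqslant dD$, this fits within the stated time.

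Given $p$ and $u$, we compute the $2m$ arguments modulo $p$, lift them to $[0,p)$, and reduce the lifts modulo all the $v$. We then look up the values, recombine them into an integer, and reduce it modulo $p$. With fast multiple reduction and Chinese remaindering (cf. \cite[chapter 10]{GG}), this takes time $m v_0^{1+o(1)} \leqslant (\log X)^{3+\eta+o(1)}$.
\end{proof}

\subsection{The tree of decomposition fields}

Fix a compatible system, and assume that $\varepsilon \leqslant 1$ and that $X$ is large. There is a constant $c_1 \geqslant 1$ such that for $p \leqslant X$, the coordinates of $a_p$ in a fixed basis of $R$ are less than $X^{c_1}/2$ in absolute value. Let $s$ be a large integer, and fix $2s$ odd primes $\ell$ for which $\rho_\ell$ exists. For each of them, let $k_0$ be the least integer such that $\ell^{sk_0}>X^{c_1}$, and let $k=2k_0$.

We call a quantity \emph{moderate} if it is $O(\ell^{Ck})$, where $C$ depends only on the system and on $\varepsilon$; the implied constant may depend on $\ell$ and $s$. Since $\ell^k=O(X^{2c_1/s})$, we may choose $s$ so that all the moderate quantities below are $O(X^{\varepsilon/2})$.

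Let $\chi$ be the $\ell$-adic cyclotomic character. For $0 \leqslant j \leqslant k$, let $G_j$ be the image of $(\rho_\ell,\chi)$ in $\GL_n(R/\ell^jR) \times (\Z/\ell^j\Z)^*$, and let $K_j$ be the corresponding number field, so that $K_0=\Q$. The order of $G_k$ is moderate, and the kernels of the maps $G_{j+1} \rightarrow G_j$ have order $O(1)$. As $K_k$ is Galois and unramified outside $\ell N_0$, the logarithm of its discriminant is moderate (cf. \cite[section 1]{SerreC}). By Minkowski's theorem on successive minima, $K_k$ is therefore defined by a monic integral polynomial of moderate bit size.

For each cyclic subgroup $Z \leqslant G_j$, let $\theta_Z$ be an algebraic integer that generates the fixed field $K_j^Z$. We call a cyclic subgroup $Z' \leqslant G_{j+1}$ a \emph{child} of $Z$ if its image in $G_j$ is $Z$. A child is generated by a lift of a fixed generator of $Z$, so $Z$ has $O(1)$ children, and $K_{j+1}^{Z'}$ has degree $O(1)$ over $K_j^Z$. Let $F_{Z'}(x,y) \in \Z[x,y]$ have a nonzero integer as its leading coefficient in $y$, and be such that $F_{Z'}(\theta_Z,y)$ is this integer times the minimal polynomial of $\theta_{Z'}$ over $K_j^Z$. All these data are obtained in polynomial time, by linear algebra, from a polynomial defining $K_k$ and from the action of $G_k$. Their total size is thus moderate.

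Let $\Delta$ be the product of $\ell N_0$, of the leading coefficients of the $F_{Z'}$, and of the discriminants of the minimal polynomials of the $\theta_Z$. The number of its digits is moderate. We store
\begin{itemize}
\item the tree formed by the subgroups $Z$,
\item the tables of lemma \ref{lem_KU}, with $\eta=\varepsilon/2$, for the constant $\Delta$ and for the coefficient of each power of $y$ in each $F_{Z'}$,
\item and for each cyclic $Z \leqslant G_k$, the list of its elements, sorted by their image in $G_1 \times (\Z/\ell^k\Z)^*$.
\end{itemize}
This takes a moderate amount of space, and of time once $K_k$ and the action of $G_k$ are known.

\subsection{Finding the Frobenius}

\begin{lem}\label{lem_frob}
Let $p \leqslant X$ be a prime such that $p \nmid \Delta$ and $p^{\# G_1} \not\equiv 1 \bmod \ell^{k_0}$. The above data yield $a_p \bmod \ell^{k_0}$ in expected time $O\big((\log X)^{4+\varepsilon}\big)$.
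\end{lem}

\begin{proof}
Since $p \nmid \Delta$, each ring $\Z[\theta_Z]$ is maximal at $p$. A prime $\fp$ of degree $1$ of $K_j^Z$ above $p$ is thus determined by $u = \theta_Z \bmod \fp \in \F_p$. For each child $Z'$, the primes of degree $1$ of $K_{j+1}^{Z'}$ above $\fp$ correspond to the roots of $F_{Z'}(u,y)$ in $\F_p$.

We construct pairs $(Z_j,u_j)$ such that there is a chain of primes $\fP_j$ of $K_j$ above $p$ for which $Z_j$ is the decomposition group of $\fP_j$, and $u_j = \theta_{Z_j} \bmod \fP_j$. The case $j=0$ is trivial. Given $(Z_j,u_j)$, we compute $F_{Z'}(u_j,y)$ for all the children $Z'$ of $Z_j$. Among those for which this polynomial has a root in $\F_p$, we take $Z_{j+1}$ of smallest order, and we let $u_{j+1}$ be such a root.

Let us check that this works. The decomposition group of any prime of $K_{j+1}$ above $\fP_j$ is a child that has a root, so $Z_{j+1}$ exists. Let $\fP_{j+1}$ be a prime above the one defined by $u_{j+1}$. It lies above $\fP_j$, because $\fP_j$ is the only prime of $K_j$ above the one defined by $u_j$. Its decomposition group is therefore a child that has a root, and it is contained in $Z_{j+1}$ because the prime defined by $u_{j+1}$ has degree $1$. By minimality, it is equal to $Z_{j+1}$.

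Each of the $k=O(\log X)$ steps takes $O(1)$ calls to lemma \ref{lem_KU} and $O(1)$ factorisations of bounded degree, so we stay within the stated time.

Let $\phi \in Z_k$ be the Frobenius element at $\fP_k$. We know that $\chi(\phi)=p$. We can also find the image of $\phi$ in $G_1$, by testing which element of $Z_1$ acts as the $p$-th power modulo $\fP_1=(p,\theta_{Z_1}-u_1)$; this is a computation in the fixed field $K_1$. We look up an element $\phi' \in Z_k$ with the same image as $\phi$ in $G_1 \times (\Z/\ell^k\Z)^*$.

Let $m=\# Z_1$. The kernel of $Z_k \rightarrow G_1$ is generated by $\phi^m$, so $\phi' = \phi^{1+mt}$ for some integer $t$ such that $p^{mt} \equiv 1 \bmod \ell^{2k_0}$. Now $p^m$ is congruent to $1$ modulo $\ell$, but not modulo $\ell^{k_0}$ since $m$ divides $\# G_1$. As $\ell$ is odd, this forces $\ell^{k_0} \mid t$. Since $\phi^m \equiv 1 \bmod \ell$, we conclude that $\phi' \equiv \phi \bmod \ell^{k_0}$, so the trace of the first component of $\phi'$ is $a_p$ modulo $\ell^{k_0}$.
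\end{proof}

\begin{proof}[Proof of theorem \ref{thm_rep}]
Call a prime $p \leqslant X$ \emph{exceptional} if it divides one of the $2s$ integers $\Delta$, or if $p^{\# G_1} \equiv 1 \bmod \ell^{k_0}$ for at least $s$ of the primes $\ell$. In the latter case, $p$ lies in one of $O(1)$ classes modulo an integer larger than $X$. There are thus $O(X^{\varepsilon/2})$ exceptional primes, and the stored data allow us to recognise them. For any other $p$, lemma \ref{lem_frob} gives $a_p$ modulo a product of at least $s$ of the $\ell^{k_0}$. This product exceeds $X^{c_1}$, so we recover $a_p$. Adding the values of $a_p$ at the exceptional primes to the table proves (i).

For (ii), we apply this to the exterior powers of the Tate modules of $A$, whose traces are the coefficients of $P_{A \bmod p}$ up to sign. We treat the exceptional primes that occur in the input by Pila's algorithm, which takes time $O(X^{\varepsilon})$ in all. The fields $K_k$ are contained in $\Q(A[\ell^k])$, so it remains to compute this field, and the action of its Galois group on $A[\ell^k]$, in moderate time.

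Fix a projective model of $A$ and equations for its group law. Given a basis of $A[\ell^j]$ with coordinates in $\Q(A[\ell^j])$, we divide it by $\ell$ by solving polynomial systems of bounded size. This takes polynomial time, by elimination and factorisation over number fields \cite{Lenstra}. We then choose as a primitive element of $\Q(A[\ell^{j+1}])$ a linear combination, with moderate integer coefficients, of the affine coordinates of the new basis. Torsion points have canonical height $0$, and hence bounded naive height, so the data have moderate size at every level. Finally, we find the automorphisms of $\Q(A[\ell^k])$ by one more factorisation, and their matrices by listing the points of $A[\ell^k]$.
\end{proof}

\begin{rk}
For a general compatible system, part (i) only asserts that the table exists. The proof shows that it can be built in time $O(X^\varepsilon)$, apart from the entries for the exceptional primes, as soon as $\rho_\ell \bmod \ell^k$ can be computed in moderate time.
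\end{rk}

\end{document}
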